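\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{tcolorbox}
\usepackage[hidelinks]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corl}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}
\setlist{topsep=3pt,itemsep=3pt}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\emphd}[1]{\textbf{\textit{#1}}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\si}{\mathsf{si}}
\newcommand{\asi}{\mathsf{asi}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\wt}{\mathsf{wt}}
\newcommand{\pr}{\mathsf{p}}
\newcommand{\de}{\mathsf{d}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\chiB}{\chi'_{\mathsf{B}}}
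\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}}

\title[Borel Vizing's theorem and separation growth]{Borel Vizing's Theorem for Graphs\\ of Subexponential Separation Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simple Borel graph $G$ of finite maximum degree $\Delta$ has a Borel proper edge-coloring with $\Delta+1$ colors whenever the separation index of $G^R$ grows subexponentially in $R$. This covers both graphs of subexponential growth and graphs of finite asymptotic separation index, and it implies that Vizing's theorem holds Baire measurably for every Borel graph of bounded degree. The proof reduces Vizing's theorem to the Lov\'asz Local Lemma. The same reduction gives a randomized \LOCAL{} algorithm for $(\Delta+1)$-edge-coloring that takes $\poly(\Delta,\log\log n)$ rounds. For multigraphs of multiplicity $\mu$, all these results hold with $\Delta+\mu$ colors.
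\end{abstract}

\maketitle

\section{Introduction}

This paper is about the number of colors needed to color the edges of an infinite graph in a definable way. The question belongs to \emphd{descriptive combinatorics}, a subject that goes back to Kechris, Solecki, and Todorcevic \cite{KST}. See \cite{Pik} for an introduction and \cite{Kec} for the background in descriptive set theory. Our graphs have no loops but may have parallel edges. The \emphd{multiplicity} $\mu$ of a graph is the largest number of edges joining two vertices, so simple graphs have $\mu\leq1$. The distance between two edges is the least distance between their endpoints.

\begin{defn}[Edge-colorings]
A \emphd{proper $q$-edge-coloring} of a graph $G$ assigns to each edge one of $q$ colors so that no two edges at the same vertex get the same color. A \emphd{proper partial} coloring $\phi$ does this on a subset $\dom(\phi)\subseteq E(G)$. The least $q$ for which $G$ has a proper $q$-edge-coloring is the \emphd{chromatic index} $\chi'(G)$.
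\end{defn}

\begin{theo}[Vizing \cite{Viz}]
A graph $G$ of finite maximum degree $\Delta$ and multiplicity $\mu$ satisfies $\chi'(G)\leq\Delta+\mu$.
\end{theo}

\begin{defn}[Borel chromatic index]
A graph $G$ is \emphd{Borel} if $V(G)$ and $E(G)$ are standard Borel spaces and the map sending an edge to its pair of endpoints is Borel. Its \emphd{Borel chromatic index} $\chiB(G)$ is the least $q$ for which there is a proper $q$-edge-coloring with Borel color classes.
\end{defn}

Vizing's bound does not hold for $\chiB$ in general.

\begin{theo}[Kechris--Solecki--Todorcevic \cite{KST}, Marks \cite{Marks}]\label{theo:marks}
Let $\Delta\geq1$. Every Borel graph $G$ of maximum degree $\Delta$ has $\chiB(G)\leq2\Delta-1$, and some simple Borel graph of maximum degree $\Delta$ attains this bound.
\end{theo}

One can try to recover Vizing's bound by ignoring a small set of vertices. For simple graphs, Greb\'ik \cite{Gre}, building on Greb\'ik and Pikhurko \cite{GP}, showed that $\Delta+1$ colors suffice off a null set. Off a meager set, the known bounds are $\Delta+2$, due to Qian and Weilacher \cite{QW}, and $\Delta+1$ in the bipartite case, due to Bowen and Weilacher \cite{BoW}. For multigraphs, Bernshteyn, Bowen, and Weilacher \cite{BBW} obtained Shannon's bound $\lfloor3\Delta/2\rfloor$ in both settings.

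One can also restrict the large-scale geometry of $G$. A graph has \emphd{subexponential growth} if its balls of radius $R$ have size $\exp(o(R))$, uniformly in the center. Bernshteyn and Dhawan \cite{BD} proved that $\chiB(G)\leq\Delta+1$ for simple Borel graphs of subexponential growth. A different kind of restriction was introduced by Conley, Jackson, Marks, Seward, and Tucker-Drob \cite{CJMST}. Let $G^R$ be the simple graph on $V(G)$ that joins distinct vertices at distance at most $R$ in $G$.

\begin{defn}[Separation index]
The \emphd{separation index} $\si(G)$ of a Borel graph $G$ is the least $s$ such that $V(G)$ splits into $s+1$ Borel sets, each inducing a subgraph with finite components. The \emphd{asymptotic separation index} is $\asi(G)=\sup_R\si(G^R)$. We call the function $R\mapsto\si(G^R)$ the \emphd{separation growth} of $G$.
\end{defn}

For simple graphs with $\asi(G)<\infty$, it is known that $\chiB(G)\leq\Delta+1+\asi(G)$ \cite{QW} and that $\chiB(G)\leq(1+o(1))\Delta$ as $\Delta\to\infty$ \cite{BeW}. In the bipartite case, $\chiB(G)\leq\Delta+\asi(G)$ \cite{BoW}. Our main result gives Vizing's bound itself, and it allows $\si(G^R)$ to be unbounded and even exponentially large.

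\begin{tcolorbox}
\begin{theo}[Borel Vizing's theorem for slow separation growth]\label{theo:main}
There is an absolute constant $K$ with the following property. Let $G$ be a Borel graph of finite maximum degree $\Delta\geq2$ and multiplicity $\mu$, and let $\epsilon=\Delta^{-K}$. If
\[
\si(G^R)\leq\exp(\epsilon R)\quad\text{for at least one integer }R\geq1/\epsilon,
\]
then $\chiB(G)\leq\Delta+\mu$.
\end{theo}
\end{tcolorbox}

\begin{corl}\label{corl:main}
Let $G$ be a Borel graph of finite maximum degree $\Delta$ and multiplicity $\mu$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $G$ has subexponential growth, then $\chiB(G)\leq\Delta+\mu$.
\item If $\asi(G)<\infty$, then $\chiB(G)\leq\Delta+\mu$.
\item For every compatible Polish topology on $V(G)$, there is a comeager Borel union $X$ of components of $G$ such that $\chiB(G[X])\leq\Delta+\mu$.
\end{enumerate}
\end{corl}

For simple graphs, part (i) is the theorem of \cite{BD}. Part (ii) applies to many graphs of exponential growth, including the Schreier graphs of free Borel actions of polycyclic groups and of the lamplighter group \cite{CJMST}. It also applies to all bounded degree Borel graphs whose components are two-ended \cite{BoW}, a case asked about by Weilacher \cite{Wei}. Part (iii) is the Baire measurable Vizing's theorem.

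Exponential growth is the right threshold in Theorem~\ref{theo:main}. Every Borel graph of maximum degree $\Delta\geq2$ has $\si(G^R)\leq\Delta^{R+1}$ by \eqref{eq:sivol} below. Hence, by Theorem~\ref{theo:marks}, the statement is false with $\epsilon=2\ln\Delta$ for each $\Delta\geq3$. We do not determine the best value of $\epsilon$.

Our second result concerns the \LOCAL{} model of distributed computing \cite{Lin}, whose close ties to descriptive combinatorics were established in \cite{Ber23}. In this model the vertices of an $n$-vertex graph are processors. They have distinct identifiers of $O(\log n)$ bits and know $n$, $\Delta$, and $\mu$. In each round they may compute freely and exchange messages of any length with their neighbors, and at the end they output the colors of their edges. In a \emphd{randomized} algorithm they may also use private random bits, and the output must be correct with probability at least $1-1/n$.

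For $(\Delta+1)$-edge-coloring of simple graphs, the fastest previous randomized algorithm we know of takes $\poly(\Delta)\log^2n$ rounds \cite{BDfast}. For bipartite graphs of bounded degree, Bourreau, Brandt, and Narayanan \cite{BBN} recently gave a deterministic algorithm with $O(\log n)$ rounds. The randomized lower bound for fixed $\Delta\geq3$ is $\Omega(\log\log n)$ \cite{CHLPU}. We match it up to a polynomial.

\begin{tcolorbox}
\begin{theo}[\LOCAL{} algorithm for Vizing's theorem]\label{theo:dist}
There is a randomized \LOCAL{} algorithm that properly colors the edges of any $n$-vertex graph of maximum degree $\Delta$ and multiplicity $\mu$ with $\Delta+\mu$ colors in $\poly(\Delta,\log\log n)$ rounds.
\end{theo}
\end{tcolorbox}

This answers the randomized case of \cite[Question~1.9]{BDfast}, which asks whether $O(\log n)$ rounds suffice for bounded $\Delta$.

Both theorems come from a reduction to the Lov\'asz Local Lemma. A \emphd{constraint satisfaction problem} (CSP) $\B$ consists of variables with a common finite range and of constraints, each of which forbids some assignments to a finite set of variables. A \emphd{solution} is an assignment that violates no constraint. We write $\pr(\B)$ for the supremum of the probability that a constraint is violated when the variables are independent and uniform. We write $\de(\B)$ for the largest number of other constraints with which a constraint shares a variable.

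We fix linear orders on $V(G)$ and $E(G)$ and use them to make all choices. A construction is \emphd{$r$-local} if what it produces at a vertex depends only on the $r$-ball around that vertex, with these orders and the input data, up to isomorphism.

\begin{tcolorbox}
\begin{theo}[Reduction to the Local Lemma]\label{theo:red}
The following holds for every sufficiently large integer $C$. Given integers $\Delta\geq2$ and $m\geq1$, put
\[
\ell=\Delta^C,\qquad L=\ell^m,\qquad R=1200\,\ell m.
\]
Let $\phi$ be a proper partial $(\Delta+\mu)$-edge-coloring of a finite or infinite graph $G$ of maximum degree $\Delta$ and multiplicity $\mu$. Then there is a simple graph $H$ on the set of uncolored edges, of maximum degree less than $L^{201}$, that joins only edges at distance at most $R$ in $G$. For each independent set $U$ of $H$ there is a CSP $\B$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
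\item the variables and constraints are attached to vertices of $G$, at most $L^{25}$ to each vertex, and each constraint involves only variables attached within distance $R/2$ of it;
\item $\pr(\B)\leq\exp(-L)$ and $\de(\B)+1\leq L^{201}$;
\item each solution of $\B$ yields a proper partial $(\Delta+\mu)$-edge-coloring with domain $\dom(\phi)\cup U$.
\end{enumerate}
The constructions of $H$, of $\B$, and of the new coloring are $O(R)$-local.
\end{theo}
\end{tcolorbox}

The proof uses multi-step Vizing chains, as developed in \cite{DHZ,GP,Ber22,Chr,BDfast}. A long alternating path can be cut short, which moves the uncolored edge to the place of the cut. There are many places to cut, but only a few paths lead to any given place. This imbalance is taken from those papers, as is the device of making consecutive paths use equal or disjoint pairs of colors. There it serves to find a short chain that ends by coloring the edge. We do not ask our chains to end. An infinite chain colors its first edge just as well, and a chain with no beginning does no harm. We therefore scatter short pieces of chains at random over the whole graph, and require only that each piece can be completed or joined to the start of another. This is a local requirement, and it fails with probability doubly exponentially small in its radius.

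We deduce Theorem~\ref{theo:main} and Corollary~\ref{corl:main} in \S\ref{sec:borel} and Theorem~\ref{theo:dist} in \S\ref{sec:dist}. Theorem~\ref{theo:red} is proved in \S\ref{sec:proof}.

\section{From Theorem~\ref{theo:red} to Theorem~\ref{theo:main}}\label{sec:borel}

Recall that a simple Borel graph of finite maximum degree $d$ has a Borel proper vertex-coloring with $d+1$ colors \cite[Proposition~4.6]{KST}. In particular,
\begin{equation}\label{eq:sivol}
\si(G^R)\leq\text{the maximum degree of }G^R.
\end{equation}

A CSP is \emphd{Borel} if its variables form a standard Borel space and its set of constraints is Borel. Let $G_\B$ be the graph on the variables of $\B$ that joins two variables when they occur in a common constraint. We use the following form of the Local Lemma.

\begin{theo}[{Bernshteyn--Weilacher \cite[Theorem~1.29]{BeW}}]\label{theo:BLLL}
Let $\B$ be a Borel CSP with $\si(G_\B)\leq s<\infty$. If $\pr(\B)\,(\de(\B)+1)^{s+1}\leq\exp(-s-1)$, then $\B$ has a Borel solution.
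\end{theo}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
Fix a large $C$ as in Theorem~\ref{theo:red} and let $K=C+12$, so that $\epsilon\leq1/(2400\ell)$. Suppose that $R_0\geq1/\epsilon$ and $\si(G^{R_0})\leq\exp(\epsilon R_0)$. Put $m=\lfloor R_0/(1200\ell)\rfloor\geq1$ and define $L$ and $R$ as in Theorem~\ref{theo:red}. Then $R\leq R_0\leq2R$, and so
\[
s:=\si(G^R)\leq\si(G^{R_0})\leq\exp(m)\leq\sqrt L.
\]
Choose the linear orders on $V(G)$ and $E(G)$ to be Borel. Since $G$ has bounded degree, the Luzin--Novikov theorem \cite[Theorem~18.10]{Kec} shows that local constructions turn Borel inputs into Borel outputs.

By \cite[Proposition~4.6]{KST}, we can split $E(G)$ into finitely many Borel sets $U_1,\dots,U_b$ so that distinct edges in the same set are at distance greater than $R$. Suppose that $\phi$ is a Borel proper partial $(\Delta+\mu)$-edge-coloring with domain $U_1\cup\dots\cup U_{i-1}$. The set $U_i$ is independent in the graph $H$ of Theorem~\ref{theo:red}, so we obtain a Borel CSP $\B$.

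Take a Borel partition of $V(G)$ witnessing $\si(G^R)=s$, and partition the variables of $\B$ according to the vertices they are attached to. Variables adjacent in $G_\B$ are attached to vertices at distance at most $R$, and each vertex carries finitely many variables. Hence this partition witnesses $\si(G_\B)\leq s$. Since $L\geq2^C$ is large,
\[
(s+1)\bigl(1+\ln(\de(\B)+1)\bigr)\leq(\sqrt L+1)(1+201\ln L)\leq L.
\]
As $\pr(\B)\leq\exp(-L)$, Theorem~\ref{theo:BLLL} gives a Borel solution of $\B$. This yields a Borel proper partial coloring with domain $U_1\cup\dots\cup U_i$. After $b$ steps, every edge is colored.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corl:main}]
The case $\Delta\leq1$ is trivial. Otherwise, the hypothesis of Theorem~\ref{theo:main} holds for all large $R$, by \eqref{eq:sivol} in case (i) and by definition in case (ii). For (iii), there is a comeager Borel union $X$ of components with $\asi(G[X])\leq1$ \cite[Theorem~4.8(b)]{CJMST}, and (ii) applies to $G[X]$.
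\end{proof}

\section{From Theorem~\ref{theo:red} to Theorem~\ref{theo:dist}}\label{sec:dist}

We need a distributed version of the Local Lemma. In the next statement, the processors are the constraints, and two of them are adjacent when they share a variable. See \cite{Dav,GHMN,FGHMN} for later work on this result.

\begin{theo}[Fischer--Ghaffari \cite{FG}, Ghaffari--Harris--Kuhn \cite{GHK}, Rozho\v{n}--Ghaffari \cite{RG}]\label{theo:DLLL}
There are a constant $c$ and a randomized \LOCAL{} algorithm that, given $d\geq2$ and a CSP $\B$ with at most $n$ constraints, $\de(\B)\leq d$, and $\pr(\B)<d^{-c}$, finds a solution with probability at least $1-1/n$ in $O(d^2)+\poly(\log\log n)$ rounds.
\end{theo}

We may assume that $\Delta\geq2$. Apply Theorem~\ref{theo:red} with $m=1$, and put $d=\ell^{201}$. We take $C$ so large that $\exp(-\ell)<d^{-c}$. Note that $d$ and $R$ are polynomial in $\Delta$. The algorithm starts with the empty coloring and repeats the following stage.
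\begin{enumerate}[label=(\arabic*)]
\item Compute $H$ for the current coloring. Mark each uncolored edge independently with probability $1/d$. An edge \emphd{wins} if it is marked and none of its $H$-neighbors is.
\item Extend the set of winners to a maximal independent set $U$ of $H$. To do so, properly color the vertices of $H$ with $d$ colors in $O(d^2+\log^*n)$ rounds on $H$ \cite{GPS}, and go through the color classes greedily.
\item Solve the CSP for $U$ by Theorem~\ref{theo:DLLL}, and update the coloring.
\end{enumerate}
A round on $H$ or on the CSP can be simulated by $O(R)$ rounds on $G$, so a stage takes $\poly(\Delta,\log\log n)$ rounds. We will run $\poly(\Delta)\log\log n$ stages. We use Theorem~\ref{theo:DLLL} with a large enough polynomial in $n$ and $\Delta$ in place of $n$, so that step (3) ever fails with probability at most $1/(2n)$. For the analysis, we may then pretend that every failed run is replaced by a correct solution.

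It remains to bound the number of stages, which we do by a shattering argument in the style of \cite{Beck}. Let $G^*$ be the graph on $E(G)$ that joins edges at distance at most $3R$. Its maximum degree is less than $b:=\Delta^{4R}$. At every stage, $H\subseteq G^*$, and edges that are not adjacent in $G^*$ have disjoint closed $H$-neighborhoods. Given the past, each uncolored edge wins with probability at least $1/(3d)$, and these events are mutually independent over any independent set $F$ of $G^*$. Thus all of $F$ is still uncolored after $T$ stages with probability at most $\exp(-T|F|/(3d))$.

Let $T=\lceil3d\ln(8b^2)\rceil$ and $s=\lceil\log_2(2\Delta n^2)\rceil$. Every connected set in $G^*$ of size at least $bs$ contains an independent set of size $s$ that is connected in $(G^*)^2$. Indeed, one can repeatedly add an element at distance exactly $2$ from those already chosen. Counting spanning trees shows that $(G^*)^2$ has at most $\Delta n(4b^2)^s$ connected sets of size $s$. Therefore, with probability at least $1-\Delta n2^{-s}\geq1-1/(2n)$, the edges left uncolored after $T$ stages induce components of size less than $bs$ in $G^*$.

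Since $U$ is maximal, each later stage colors at least a $1/d$ fraction of the remaining edges in each such component. So $\lceil d\ln(bs)\rceil$ more stages finish the coloring. The total is $\poly(\Delta)\log\log n$ stages, which proves Theorem~\ref{theo:dist}.

We note that $b$ stages always suffice when step (3) succeeds, because in each stage every uncolored edge or one of its $G^*$-neighbors gets colored. For fixed $\Delta$, the algorithm thus needs only a bounded number of calls to the Local Lemma. If each call can be carried out in $O(\log\log n)$ rounds, as Chang and Pettie \cite{CP} conjecture, then the lower bound of \cite{CHLPU} is attained.

\section{Proof of Theorem~\ref{theo:red}}\label{sec:proof}

Fix $G$, $\phi$, and the parameters of Theorem~\ref{theo:red}. Put $q=\Delta+\mu\leq\Delta^2$ and $D=\Delta^{12}\geq3q^5$. We assume throughout that $C$ is large, so $\ell$ exceeds any fixed power of $D$ that we need.

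\subsection{Tasks}

Let $N[v]$ be the closed neighborhood of a vertex $v$, and let $M(v)$ be the set of colors \emphd{missing} at $v$, that is, not used by $\phi$ on the edges at $v$. Since $|M(v)|\geq\mu$, we can choose a color $\kappa(f,y)\in M(y)$ for each edge $f$ and each endpoint $y$ of $f$ so that $\kappa(f,y)\neq\kappa(f',y)$ for distinct parallel edges $f$, $f'$.

Suppose that $\Gamma$ is a pair of colors and a vertex $z$ misses at least one of them. Then the component of $z$ in the subgraph of edges with colors in $\Gamma$ is a path starting at $z$, which may be trivial or infinite. We call it the \emphd{$\Gamma$-path from $z$}.

\begin{defn}[Tasks]
A \emphd{task} is a triple $t=(x,e,\Gamma)$ of one of two kinds:
\begin{itemize}
\item $e$ is an uncolored edge, $x$ is its smaller endpoint, and $\Gamma=\varnothing$. This task is called a \emphd{source} and is denoted by $t_e$.
\item $e$ is a colored edge, $x$ is an endpoint of $e$, and $\Gamma$ is a pair of colors with $\phi(e)\in\Gamma$ and $\Gamma\cap M(x)=\varnothing$.
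\end{itemize}
The vertex $x_t:=x$ is the \emphd{pivot} of $t$.
\end{defn}

A task of the second kind describes how to recolor $e$ if a path with colors $\Gamma$ is cut at $e$. We attach a Vizing fan to each task $t=(x,e,\Gamma)$, following the version of Vizing's argument in \cite{MG}. Put $e_0=e$. Given an edge $e_j$ at $x$, let $y_j$ be its other endpoint and let $c_j=\kappa(e_j,y_j)$. We stop if one of the following holds:
\begin{enumerate}[label=(F\arabic*)]
\item $c_j\in M(x)$;
\item $c_j\in\Gamma$;
\item $c_j=c_i$ for some $i<j$.
\end{enumerate}
Otherwise, we let $e_{j+1}$ be the edge at $x$ of color $c_j$ and continue. At the final index $j$, exactly one of the three conditions holds. The colors $c_0,\dots,c_{j-1}$ are distinct and lie outside $M(x)\cup\Gamma$, so the edges $e_0,\dots,e_j$ are distinct.

Some tasks also receive a pair of colors $\Pi_t$ and a path $\overline P_t$.
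\begin{itemize}
\item In case (F1), and in case (F2) with $c_j=\phi(e)$, the task has no path.
\item In case (F2) with $c_j\neq\phi(e)$, we let $\Pi_t=\Gamma$ and let $\overline P_t$ be the $\Gamma$-path from $y_j$.
\item In case (F3), we let $\Pi_t=\{\min M(x),c_j\}$ and let $\overline P_t$ be the $\Pi_t$-path from $x$. Here $\Pi_t\cap\Gamma=\varnothing$.
\end{itemize}
The task is \emphd{terminal} if it has no path or if $\overline P_t$ has at most $2\ell$ edges. Let $P_t$ be the initial part of $\overline P_t$ with $2\ell$ edges, or all of $\overline P_t$ if it is shorter. If $t$ has no path, then $P_t$ is empty. The \emphd{footprint} of $t$ is $Z_t=N[x]\cup V(P_t)$. Two tasks \emphd{conflict} if their footprints meet.

We claim that
\begin{equation}\label{eq:foot}
\text{every vertex lies in the footprints of at most $q^5$ tasks.}
\end{equation}
Indeed, if $v\in Z_t$, then $x_t\in N[z]$, where $z$ is either $v$ or an endpoint of a maximal two-colored path through $v$. There are at most $1+2\binom q2\leq q^2$ choices for $z$, then at most $\Delta+1\leq q$ choices for $x_t$, and at most $\Delta q\leq q^2$ tasks with a given pivot.

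Let $t$ be nonterminal. Write $v_0,\dots,v_{2\ell}$ for the vertices of $P_t$ in order, and $f_i$ for its edge between $v_{i-1}$ and $v_i$. For $1\leq i\leq2\ell$, the vertex $v_i$ is interior to $\overline P_t$, so $t'=(v_i,f_i,\Pi_t)$ is a task. We call $t'$ \emphd{eligible} if
\begin{enumerate}[label=(E\arabic*)]
\item $Z_{t'}\cap N[x_t]=\varnothing$, and
\item if $t'$ has a path and $\Pi_{t'}=\Pi_t$, then $P_{t'}$ and $P_t$ are vertex-disjoint.
\end{enumerate}
If (E2) fails, then $P_{t'}$ starts at an endpoint of $\overline P_t$. So the footprint of an ineligible task contains one of at most $\Delta+3$ specified vertices, and by \eqref{eq:foot} there are at most $(\Delta+3)q^5\leq\ell$ ineligible tasks. The first $\ell$ eligible tasks are the \emphd{children} of $t$, and $t$ is their \emphd{parent}. Terminal tasks have no children, and sources have no parents.

The footprint of a parent contains the pivot of each child. Also, $Z_t$ has at most $3\ell$ vertices, all within distance $3\ell$ of $x_t$. Together with \eqref{eq:foot} and (E1), this gives the following.

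\begin{lemma}\label{lem:tasks}
Every nonterminal task has $\ell$ children, none equal to itself. Every task has at most $D$ parents and conflicts with at most $D\ell$ tasks, including itself and its children. The pivots of conflicting tasks are at distance at most $6\ell$ in $G$.\qed
\end{lemma}

The \emphd{distance} between tasks is their distance in the graph of conflicts. A ball of radius $r$ in this graph contains at most $(D\ell)^r$ tasks.

\subsection{Routings}

\begin{defn}[Routings]
A \emphd{routing} is a set $S$ of tasks together with an injective map $t\mapsto t^+$ that sends each nonterminal $t\in S$ to a child $t^+\in S$ of $t$, such that distinct $s,t\in S$ conflict only if $t=s^+$ or $s=t^+$.
\end{defn}

The orbits of $t\mapsto t^+$ may be infinite or cyclic, and they need not start at sources.

\begin{lemma}\label{lem:routing}
Let $S$ be a routing and let $U$ be the set of uncolored edges $e$ with $t_e\in S$. Then an $O(\ell)$-local construction gives a proper partial $q$-edge-coloring with domain $\dom(\phi)\cup U$.
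\end{lemma}

\begin{proof}
For each $t\in S$ that has a path, define the \emphd{switch} of $t$ as follows. If $t$ is terminal, exchange the two colors on $P_t$. Otherwise $t^+=(v_i,f_i,\Pi_t)$ for some $i$. In that case, uncolor $f_i$ and exchange the two colors on $f_1,\dots,f_{i-1}$.

A single switch keeps the coloring proper, and it affects only the colors in $\Pi_t$ at the vertices of $P_t$. Suppose that $s,t\in S$ are distinct and $P_s$ meets $P_t$. Then one is the successor of the other, say $t=s^+$. By construction, $\Pi_t$ is equal to or disjoint from $\Pi_s$, and (E2) rules out equality. So each color at each vertex is affected by at most one switch. Hence we can perform all the switches at once and obtain a proper partial coloring $\psi$.

Call $t\in S$ \emphd{due} if it is a source or equals $s^+$ for some $s\in S$. In the latter case $s$ is unique, and we denote it by $t^-$. The edges in $\dom(\phi)\cup U$ that $\psi$ leaves uncolored are exactly the edges of the due tasks. By (E1), the sets $N[x_t]$ for $t\in S$ are pairwise disjoint. It therefore suffices to show that the edge of a due task $t=(x,e,\Gamma)$ can be colored by changing $\psi$ only on edges at $x$.

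Use the notation of the fan of $t$, with final index $j$. We will find $h\leq j$ and colors $\gamma_0,\dots,\gamma_h$ such that, with respect to $\psi$,
\begin{equation}\label{eq:shift}
\begin{gathered}
\text{$e_{a+1}$ has color $\gamma_a$ for $a<h$,}\qquad\text{$x$ misses $\gamma_h$,}\\
\text{and $y_a$ misses $\gamma_a$ for $a\leq h$.}
\end{gathered}
\end{equation}
These colors are then distinct, and giving $e_a$ the color $\gamma_a$ for all $a\leq h$ produces a proper coloring in which $e$ is colored.

By (E1), the only switches that affect vertices of $N[x]$ are those of $t$ and $t^-$. The switch of $t^-$ affects only the colors in $\Gamma$.

\smallskip
\emph{Case \textup{(F1)}.} The task $t$ has no path, and $c_0,\dots,c_j\notin\Gamma$. So \eqref{eq:shift} holds with $h=j$ and $\gamma_a=c_a$.

\smallskip
\emph{Case \textup{(F2)}.} Here $\Gamma\neq\varnothing$, so $t^-$ exists. Only colors in $\Gamma$ are affected on $N[x]$. The switch of $t^-$ uncolors $e$ and leaves the other edge at $x$ with a color in $\Gamma$ unchanged. If $t$ has a path, then it avoids $x\in V(P_{t^-})$ by (E2). Thus $x$ misses $\phi(e)$ in $\psi$.

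Since $t^-$ is nonterminal, the only vertex of $P_{t^-}$ that misses a color of $\Gamma$ in $\phi$ is its first vertex. That vertex lies in $N[x_{t^-}]$, which is disjoint from $N[x]$. Hence $y_j\notin V(P_{t^-})$. If $c_j=\phi(e)$, then $y_j$ still misses $\phi(e)$ in $\psi$. Otherwise $P_t$ starts at $y_j$, and the switch of $t$ removes the color $\phi(e)$ from $y_j$ if it was present. So \eqref{eq:shift} holds with $h=j$, $\gamma_j=\phi(e)$, and $\gamma_a=c_a$ for $a<j$.

\smallskip
\emph{Case \textup{(F3)}.} Let $\alpha=\min M(x)$ and $\beta=c_i=c_j$, where $i<j$. For $a\notin\{i,j\}$, the color $c_a$ lies outside $\Gamma\cup\{\alpha,\beta\}$ and is unaffected on $N[x]$. The colors $\alpha$ and $\beta$ are affected there only by the switch of $t$. The first edge of $P_t$ is $e_{i+1}$, and by (E1) this switch does not uncolor it. So $\psi(e_{i+1})=\alpha$, and $x$ misses $\beta$ in $\psi$.

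If $y_i\notin V(P_t)$, then $y_i$ still misses $\beta$, and we take $h=i$ and $\gamma_a=c_a$. Suppose that $y_i\in V(P_t)$. As $y_i$ misses $\beta$ in $\phi$, it is the last vertex of $\overline P_t$. Hence $t$ is terminal and $y_i$ misses $\alpha$ in $\psi$. We have $y_j\neq y_i$ by the choice of $\kappa$, so $y_j\notin V(P_t)$ and $y_j$ still misses $\beta$. We take $h=j$, $\gamma_i=\alpha$, and $\gamma_a=c_a$ for $a\neq i$.
\end{proof}

It remains to find a routing with prescribed sources. For this we use only Lemma~\ref{lem:tasks} and the fact that sources have no parents.

\subsection{Safe walks}

A \emphd{walk} of length $k$ is a sequence of tasks $w=(w_0,\dots,w_k)$ in which each task after the first is a child of the preceding one. Its \emphd{weight} is $\wt(w)=\ell^{-k}$. This is the probability that a random walk from $w_0$, moving to uniformly random children, begins with $w$. By the bound on the number of parents, for any set $Z$ of tasks,
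\begin{equation}\label{eq:back}
\text{at most $|Z|D^k$ walks of length $k$ end in $Z$.}
\end{equation}

To keep walks from running into themselves, we use a potential function. A \emphd{threat} to $w=(w_0,\dots,w_k)$ is a pair $(i,u)$, where $0\leq i\leq k$ and $u=(u_0,\dots,u_j)$ is a walk, such that
\[
u_0=w_k,\qquad2\leq k+j-i\leq60m,\qquad\text{and $u_j$ conflicts with $w_i$.}
\]
The \emphd{value} of this threat is $(4/\ell)^j$. Let $\Phi(w)$ be the total value of the threats to $w$. We call $w$ \emphd{safe} if $\Phi(w')<1$ for every initial part $w'$ of $w$, including $w$ itself.

\begin{lemma}\label{lem:safe}
Safe walks have the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Consecutive terms of a safe walk form a safe walk.
\item In a safe walk of length at most $60m$, nonconsecutive terms do not conflict.
\item Every walk of length $0$ is safe. A safe walk that ends in a nonterminal task has at least $\ell/2$ safe extensions by one step.
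\end{enumerate}
\end{lemma}

\begin{proof}
Deleting terms from the beginning of a walk only removes threats, which gives (i). If $w_i$ conflicts with $w_k$ and $2\leq k-i\leq60m$, then $(i,(w_k))$ is a threat of value $1$ to $(w_0,\dots,w_k)$. This gives (ii).

For (iii), note that by \eqref{eq:back} the threats to any walk $(w_0,\dots,w_k)$ with $i=k$ have total value at most
\[
D\ell\sum_{j\geq2}(4D/\ell)^j\leq32D^3/\ell\leq1/4.
\]
In particular, walks of length $0$ are safe. Now let $w=(w_0,\dots,w_k)$ be safe with $w_k$ nonterminal, and write $wt$ for its extension by a child $t$ of $w_k$. If $(i,u)$ is a threat to $wt$ with $i\leq k$, then prepending $w_k$ to $u$ gives a threat to $w$ whose value is $4/\ell$ times as large. Different choices of $t$ and $(i,u)$ give different threats to $w$. Hence
\[
\sum_t\Phi(wt)\leq\frac\ell4\,\Phi(w)+\frac\ell4<\frac\ell2,
\]
so fewer than $\ell/2$ children $t$ have $\Phi(wt)\geq1$.
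\end{proof}

\subsection{The constraint satisfaction problem}

Let $H$ join distinct uncolored edges $e$ and $f$ when $t_e$ and $t_f$ are at distance at most $200m$. The maximum degree of $H$ is less than $(D\ell)^{200m}\leq L^{201}$. By Lemma~\ref{lem:tasks}, edges adjacent in $H$ are at distance at most $R$ in $G$. Fix an independent set $U$ of $H$.

\begin{defn}[Pieces]
A \emphd{seed} is a walk $(t_e)$ of length $0$ with $e\in U$. A \emphd{segment} is a safe walk that does not start at a source, and that either has length $24m$ or is shorter and ends in a terminal task. Seeds and segments are called \emphd{pieces}. A piece is \emphd{open} if its last task is nonterminal. Two distinct pieces \emphd{clash} if
\begin{itemize}
\item they contain tasks at distance at most $5m$, or
\item both are open and their last tasks are at distance at most $24m$.
\end{itemize}
\end{defn}

Our CSP has one variable for each segment $\tau$, with range $\{1,\dots,L^{33}\}$. We call $\tau$ \emphd{active} if its variable is at most $L^{24}\wt(\tau)$. Under a uniformly random assignment, the segments are active independently, with probabilities
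\[
p_\tau=L^{-9}\,\wt(\tau).
\]
Seeds are always active. A piece is \emphd{kept} if it is a seed, or if it is an active segment that clashes with no active piece. Since $U$ is independent in $H$, no two kept pieces clash.

\begin{defn}[Links]
Let $\sigma$ be an open piece. A \emphd{link} of $\sigma$ is a walk $u=(u_0,\dots,u_j)$ starting at the last task of $\sigma$ such that:
\begin{itemize}
\item the walk $\sigma u$ obtained by continuing $\sigma$ along $u$ is safe, and
\item either $j=36m$, or $j<36m$ and $u_j$ is terminal.
\end{itemize}
The link is \emphd{short} if $j<12m$ and \emphd{long} otherwise. The \emphd{target} of a long link is $(u_{12m},\dots,u_j)$, which is a segment by Lemma~\ref{lem:safe}(i). The \emphd{inner tasks} of a link are the $u_i$ with $1\leq i<12m$.

A piece other than the target \emphd{obstructs} $u$ if it clashes with the target, or if it contains a task that conflicts with an inner task $u_i$ with $i\geq5m$. The link is \emphd{free} if no active piece obstructs it and its target, if it has one, is active.
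\end{defn}

The CSP $\B$ has one constraint for each open piece $\sigma$, whether active or not:
\[
B_\sigma:\quad\text{$\sigma$ has a free link.}
\]
A piece that obstructs a link of $\sigma$ has a task within distance $24m$ of that link. Since $36m+24m+24m<100m$, we see that
\begin{equation}\label{eq:near}
\begin{gathered}
\text{all targets and obstructing pieces of links of $\sigma$}\\
\text{lie entirely within distance $100m$ of the last task of $\sigma$.}
\end{gathered}
\end{equation}
We let the variables of $B_\sigma$ be those of the segments that lie entirely within this distance.

Attach each variable to the pivot of the first task of its segment, and attach $B_\sigma$ to the pivot of the last task of $\sigma$. At most $L^{24}$ segments start at a given task, and at most $D^{24m}+1$ open pieces end at it. Each vertex is the pivot of at most $D$ tasks. With Lemma~\ref{lem:tasks}, this gives part (i) of Theorem~\ref{theo:red}, as well as
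\[
\de(\B)+1\leq(D\ell)^{200m}(D^{24m}+1)\leq L^{201}.
\]
The next lemma and Lemma~\ref{lem:routing} give part (iii).

\begin{lemma}\label{lem:solution}
Every solution of $\B$ yields a routing whose sources are exactly the tasks $t_e$ with $e\in U$.
\end{lemma}

\begin{proof}
Choose a free link for each kept open piece. The target of a free link is kept. List the tasks of all kept pieces and the inner tasks of all chosen links. Each nonterminal entry has a successor in the list: the next task in its piece or, for last tasks of pieces and for inner tasks, the next task in the chosen link.

No two chosen links have the same target, since otherwise the last tasks of their pieces would be within distance $24m$ and the pieces would clash. So no entry is the successor of two entries. We now check that two different entries conflict only if one is the successor of the other.
\begin{itemize}
\item Tasks of different kept pieces do not conflict, because the pieces do not clash. For tasks of the same piece, use Lemma~\ref{lem:safe}(ii).
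\item Suppose that inner tasks of the links of two different pieces conflict. Then the last tasks of these open pieces are at distance at most $2(12m-1)+1$, so the pieces clash, which is impossible. For inner tasks of the same link, use Lemma~\ref{lem:safe}(ii).
\item Suppose that an inner task $u_i$ of the link $u$ of $\sigma$ conflicts with a task of a kept piece $\rho$. If $\rho$ is $\sigma$ or the target of $u$, apply Lemma~\ref{lem:safe}(ii) to $\sigma u$, which has length at most $60m$. Otherwise $\rho$ clashes with $\sigma$ if $i<5m$ and obstructs $u$ if $i\geq5m$. Both are impossible.
\end{itemize}
Every task conflicts with itself and differs from its children, so it also follows that no task is listed twice. The listed tasks therefore form a routing. Sources occur in the list only as seeds, and all seeds are kept.
\end{proof}

Each definition above inspects only tasks within distance $O(m)$, so all our constructions are $O(R)$-local. It remains to bound $\pr(\B)$.

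\subsection{The probability of a violation}

We write $A\lesssim A'$ if $A\leq\Delta^{O(m)}A'$, where the implied constant is absolute and in particular independent of $C$. This notation absorbs factors such as $m$, $2^{O(m)}$, and $D^{O(m)}$. Since $L=\Delta^{Cm}$, each absorbed factor is at most $L^{1/4}$ once $C$ is large.

No segment is a proper initial part of another. Hence the segments that begin with a given walk $w$ have total weight at most $\wt(w)$. The same holds for the links of a given piece.

\begin{lemma}\label{lem:weights}
Let $\rho$ be a piece and let $\sigma$ be an open piece.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The segments containing a given task have total weight at most $2$.
\item The segments that clash with $\rho$ have total weight $\lesssim L^5$.
\item The links of $\sigma$ have total weight between $2^{-36m}$ and $1$.
\item The links of $\sigma$ obstructed by $\rho$ have total weight $\lesssim L^{-4}$.
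\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:back}, the segments in which the given task has index $i$ have total weight at most $(D/\ell)^i$. Sum over $i$.

(ii) At most $(24m+1)(D\ell)^{5m}\lesssim L^5$ tasks lie within distance $5m$ of $\rho$, and we apply (i) to each of them. Open segments have length $24m$. By \eqref{eq:back}, those that end within distance $24m$ of the last task of $\rho$ have total weight at most $(D\ell)^{24m}(D/\ell)^{24m}\lesssim1$.

(iii) Continue $\sigma$ at random until it reaches a terminal task or has taken $36m$ more steps. The total weight of the links is the probability that the result is safe. By Lemma~\ref{lem:safe}(iii), each step preserves safety with probability at least $1/2$.

(iv) At most $(24m+1)D\ell$ tasks conflict with a task of $\rho$. By \eqref{eq:back}, the links that have one of them as an inner task of index at least $5m$ have total weight at most
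\[
(24m+1)D\ell\sum_{i\geq5m}(D/\ell)^i\lesssim\ell^{1-5m}\leq L^{-4}.
\]
A segment $\tau$ is the target of at most $D^{12m}$ links of $\sigma$, each of weight $L^{-12}\wt(\tau)$. So by (ii), the links whose targets clash with $\rho$ have total weight $\lesssim L^{-7}$.
\end{proof}

We use two standard facts about a sum $Y$ of independent indicator variables with mean $\lambda$. The union bound gives $\mathbb P[Y\geq k]\leq\lambda^k/k!$ for integers $k\geq1$, and the Chernoff bound gives $\mathbb P[Y<\lambda/2]\leq\exp(-\lambda/8)$. The argument with disjoint pairs in the next proof follows Erd\H{o}s and Tetali \cite{ET}.

\begin{lemma}\label{lem:prob}
An open piece $\sigma$ has no free link with probability at most $\exp(-L)$.
\end{lemma}

\begin{proof}
Distinct seeds are at distance greater than $200m$. By \eqref{eq:near}, at most one seed obstructs any links of $\sigma$. Call a link \emphd{available} if no seed obstructs it. By Lemma~\ref{lem:weights}(iii) and (iv), the available links have total weight at least $2^{-36m-1}$. Thus one of the following two cases occurs.

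\smallskip
\emph{Case 1: the available short links have total weight at least $2^{-36m-2}$.}
Let $Y$ be the number of active segments that obstruct a short link of $\sigma$. The links of $\sigma$ have at most $2\ell^{12m-1}$ inner tasks in all, and these conflict with at most $2DL^{12}$ tasks. By Lemma~\ref{lem:weights}(i), the mean $\lambda$ of $Y$ satisfies $\lambda\lesssim L^{-9}L^{12}=L^3$.

If no link is free, then every available short link is obstructed by an active segment, and Lemma~\ref{lem:weights}(iv) gives $Y\gtrsim L^4$. In particular, $Y\geq k:=\lceil L^{7/2}\rceil$. This has probability at most
\[
\lambda^k/k!\leq(3\lambda/k)^k\leq\exp(-k)\leq\exp(-L).
\]

\smallskip
\emph{Case 2: the available long links have total weight at least $2^{-36m-2}$.}
Let $A$ be the set of their targets. For each $\tau\in A$, fix one available link $u^\tau$ with target $\tau$. Its weight is $L^{-12}\wt(\tau)=L^{-3}p_\tau$. Each target belongs to at most $D^{12m}$ links, so $\Lambda:=\sum_{\tau\in A}p_\tau$ satisfies $\Lambda\gtrsim L^3$. Hence
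\[
L^{5/2}\leq\Lambda\leq L^3.
\]
For a segment $\rho$ and $\tau\in A$, write $\rho\rhd\tau$ if $\rho$ obstructs $u^\tau$. This implies $\rho\neq\tau$. The link $u^\tau$ is free exactly when $\tau$ is active and no $\rho$ with $\rho\rhd\tau$ is active.

For fixed $\rho$, Lemma~\ref{lem:weights}(iv) gives $\lambda_\rho:=\sum_{\tau:\,\rho\rhd\tau}p_\tau\lesssim L^3L^{-4}$. For fixed $\tau$, parts (i) and (ii) of that lemma give $\sum_{\rho:\,\rho\rhd\tau}p_\rho\lesssim L^{-9}(12mD\ell+L^5)\lesssim L^{-4}$. Since $\Lambda\leq L^3$, we conclude that
\begin{equation}\label{eq:pairs}
\lambda_\rho\leq1\text{ for every }\rho,\qquad\text{and}\qquad\sum_\rho p_\rho\lambda_\rho=\sum_{(\rho,\tau):\,\rho\rhd\tau}p_\rho p_\tau\leq1.
\end{equation}
Call $(\rho,\tau)$ an \emphd{active pair} if $\rho\rhd\tau$ and both segments are active. Consider three events:
\begin{enumerate}[label=(\alph*)]
\item fewer than $\Lambda/2$ members of $A$ are active;
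\item some $\rho$ is the first entry of at least $L$ active pairs;
\item there are $L$ active pairs, no two of which share a segment.
\end{enumerate}
Event (a) has probability at most $\exp(-\Lambda/8)$. By \eqref{eq:pairs} and the union bound, event (b) has probability at most $\sum_\rho p_\rho\lambda_\rho^L/L!\leq1/L!$. Likewise, event (c) has probability at most $(\sum_\rho p_\rho\lambda_\rho)^L/L!\leq1/L!$. These three bounds sum to at most $\exp(-L)$.

Suppose that none of the three events occurs. Take a maximal family of active pairs no two of which share a segment, and let $W$ be the set of segments in it. Then $|W|<2L$. If $\tau\in A$ is active and $u^\tau$ is not free, then by maximality either $\tau\in W$, or $(\rho,\tau)$ is an active pair for some $\rho\in W$. Since (b) does not occur, there are at most $|W|L<2L^2\leq\Lambda/2$ such $\tau$. At least $\Lambda/2$ members of $A$ are active, so some link $u^\tau$ is free.
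\end{proof}

Lemma~\ref{lem:prob} shows that $\pr(\B)\leq\exp(-L)$, which completes the proof of Theorem~\ref{theo:red}.

\end{document}
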